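\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bc}{\mathbf c}
\newcommand{\bT}{\mathbf T}
\newcommand{\rd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[1]{\medskip\noindent{\bf #1:}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
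\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\begin{document}

\title{A proof of the Arnold conjecture by exchanging tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that a nondegenerate periodic Hamiltonian on any closed
symplectic manifold $M$ has at least $\dim H_*(M;\Q)$ contractible periodic
orbits. We count solutions of a perturbed Cauchy--Riemann equation on one fixed
sphere with a long neck. A determinant formed from these counts is nonzero by
Poincar\'e duality. If there were too few orbits, its terms would cancel in
pairs, by exchanging the tails of two spheres that pass the same orbit. Sphere
bubbles are excluded by an explicit multivalued perturbation and a dimension
count. The proof uses no gluing theorem, no broken trajectories, and no theory
of virtual fundamental classes.
\end{abstract}

\maketitle

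\section{Introduction}

Consider a closed symplectic manifold $(M,\omega)$ of dimension $2d$ and a
smooth function $H:S^1\times M\to\R$, where $S^1=\R/2\pi\Z$. Define $X_H$ by
$\omega(X_H,\cdot)=\rd H_t$, and write $\cP(H)$ for the set of contractible
loops $\gamma:S^1\to M$ with $\dot\gamma=X_H(t,\gamma)$. We assume that these
orbits are nondegenerate: the linearized time $2\pi$ flow at $\gamma(0)$ does
not have the eigenvalue $1$. Then $\cP(H)$ is finite. Arnold \cite{Ar}
conjectured that the number of orbits obeys the same lower bounds as the number
of critical points of a Morse function. For the bound by the Morse number, a
counterexample is given in the recent preprint \cite{OA}. Our subject is the
bound by the Betti numbers.

\begin{thm}\label{thm:arnold}
For every closed symplectic manifold $(M,\omega)$ and every nondegenerate
$H:S^1\times M\to\R$ we have
$$\textstyle \#\cP(H)\;\ge\;\sum_{i=0}^{\dim M}\dim H_i(M;\Q).$$
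\end{thm}

This is due to Conley--Zehnder \cite{CZ} for tori, to Floer \cite{Fl} for
monotone manifolds, and to Hofer--Salamon and Ono \cite{HS,On} for semipositive
ones. In general, multiply covered spheres of negative Chern number obstruct
transversality. They have been treated by virtual fundamental chains
\cite{FO,LT,Ru,Pa}, by polyfolds \cite{FW}, and, for rational $[\omega]$, by
Donaldson divisors \cite{CW}. Refined virtual methods give stronger bounds that
detect torsion \cite{AB,BX,Re}; we do not recover those. These proofs of the
general case work with spaces of broken trajectories, which have to be glued,
regularized and oriented coherently. Our aim is a proof of
Theorem~\ref{thm:arnold} in which such spaces do not occur.

\begin{rmk}
Beyond elementary differential and symplectic geometry we use elliptic theory on
$\CP^1$, Gromov compactness for spheres, the Sard--Smale theorem, and Thom's
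representation of rational homology classes by manifolds. These are stated in
Appendix~\ref{app}. In particular we do not assume the existence of
Gromov--Witten invariants. Multiple covers are dealt with in
\S\ref{sec:frames} and \S\ref{sec:count}.
\end{rmk}

To describe the proof, we may assume that $M$ is connected and $d>0$. Put
$k:=\dim H_*(M;\Q)$. By Poincar\'e duality and Fact~\ref{fact:thom} there are
smooth maps from closed oriented manifolds
$$\alpha_i:P_i\to M,\qquad \beta_j:Q_j\to M\qquad(1\le i,j\le k)$$
such that each $\alpha_i$ is transverse to each $\beta_j$, and the intersection
number $\alpha_i\cdot\beta_j$ is nonzero exactly when $i=j$. This number is zero
by definition if the dimensions are not complementary, and in dimension $0$ we
use a positively oriented point. We will count spheres that connect $\alpha_i$
to $\beta_j$. The outcome, proven in Lemmas~\ref{lem:count} and
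\ref{lem:involution}, is the following.

\begin{thm}\label{thm:main}
There are finite sets $\cM_{ij}$ for $1\le i,j\le k$, whose elements $\bu$ have
an area $a(\bu)\in\R$ and a weight $w(\bu)\in\Q$, with these properties.
\begin{enumerate}
\item[(i)] The total weight $w_{ij}(a)$ of the elements of $\cM_{ij}$ of area
$a$ satisfies $w_{ij}(a)=0$ for $a<0$ and $w_{ij}(0)=\pm\,\alpha_i\cdot\beta_j$.
\item[(ii)] Let $\cT$ be the set of tuples $(\pi;\bu_1,\dots,\bu_k)$ with
$\pi\in S_k$, $\bu_i\in\cM_{i\pi(i)}$, and $\sum_i a(\bu_i)=0$. If
$\#\cP(H)<k$, then $\cT$ has an involution which multiplies
$\sgn(\pi)\prod_i w(\bu_i)$ by $-1$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:arnold}]
If real numbers $a_1,\dots,a_k$ have sum zero, then either they all vanish or
one of them is negative. So (i) gives
$$
\sum_{\cT}\sgn(\pi)\prod_i w(\bu_i)
=\sum_{\pi}\sgn(\pi)\sum_{a_1+\dots+a_k=0}\ \prod_i w_{i\pi(i)}(a_i)
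=\det\bigl(w_{ij}(0)\bigr)\ne0 .
$$
If $\#\cP(H)<k$, then the left hand side vanishes by (ii).
\end{proof}

The involution comes from the pigeonhole principle. The $k$ spheres of a tuple
have bounded total energy, so somewhere on a long neck all of them are close to
periodic orbits. If there are fewer than $k$ orbits, two spheres are close to
the same one, and we exchange their tails. In \S\ref{sec:orbit} we modify the
Floer equation by an exponentially small term, so that this exchange takes exact
solutions to exact solutions. In \S\ref{sec:frames} we assign to each map a
finite set of parametrized disks in its domain, called frames. In
\S\ref{sec:moduli} we give the frames distinct colours and perturb the equation
on each disk according to its colour. Every bubble then carries a perturbation
of its own, which yields compactness and part (i) in \S\ref{sec:count}. The
perturbation is local in the domain, so it is carried along by the exchange.
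This yields part (ii) in \S\ref{sec:exchange}.

\begin{rmk}\label{rmk:credit}
(i) The closest earlier proof in outline is that of Filippenko--Wehrheim
\cite{FW}, which builds on \cite{PSS} and on their joint work with Albers and
Fish. They use the same spheres, and Theorem~\ref{thm:main}(i) is a version of
their triangularity argument. They stretch the neck to infinite length and use
polyfold descriptions of the limits to factor an isomorphism of Morse homology
through the vector space spanned by $\cP(H)$. Here the involution replaces this
factorization. Long finite necks are also familiar from cuplength estimates;
see \cite{Sc,AH}.

\smallskip\noindent(ii)
The closest earlier perturbation scheme is that of Cieliebak--Mohnke \cite{CM},
extended to Floer theory by Charest--Woodward \cite{CW}. They label the
intersections of a curve with a Donaldson divisor, let the equation depend on
the labelled points, divide by the number of labellings, and exclude bubbles by
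counting dimensions. Our frames play the role of these points, and require
neither a divisor nor rationality of $[\omega]$. Multivalued perturbations and
their weighted counts go back to \cite{FO,LT}; see also \cite{CMS}. Slices and
cutoff functions for the reparametrization action appear in many virtual
constructions, e.g.\ \cite{LT,CLW}. Absorbing an inhomogeneous term by passing
to a graph is Gromov's device \cite{Gr}.

\smallskip\noindent(iii)
Cancelling the terms of a determinant by exchanging tails of paths is the
argument of Karlin--McGregor, Lindstr\"om and Gessel--Viennot \cite{KM,Li,GV}.
The rotation that compares signs in Lemma~\ref{lem:exchange} is adapted from
Bauer's permutation of necks in Seiberg--Witten theory \cite{Ba}.
\end{rmk}

\section{The Floer equation near a periodic orbit}\label{sec:orbit}

This section makes the Floer equation linear near each orbit, and then decouples
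the two ends of a long cylinder.

\subsection{Linear charts}

Write $B(r)\subset\R^{2d}$ for the closed ball of radius $r$ and $J_0$ for the
standard complex structure.

\begin{lem}\label{lem:charts}
After a change of $H$ that preserves $\cP(H)$ and nondegeneracy, there are
$\epsilon>0$, a loop $J_t$ of $\omega$-compatible almost complex structures, and
for each $\gamma\in\cP(H)$ a loop of symplectic embeddings
$\theta^\gamma_t:B(3\epsilon)\to M$ with $\theta_t^\gamma(0)=\gamma(t)$ and
$(\theta^\gamma_t)^*J_t=J_0$, such that the following holds. For each $t$ the
images of the $\theta_t^\gamma$ are disjoint, and
$u(s,t)=\theta_t^\gamma(\xi(s,t))$ satisfies
$$
\partial_su+J_t(\partial_tu-X_H)=\rd\theta^\gamma_t(\xi)\,
(\partial_s\xi+A_\gamma\xi),\qquad A_\gamma=J_0\partial_t+S_\gamma(t).
$$
Here $S_\gamma(t)$ is a symmetric matrix, and $A_\gamma$ is self-adjoint and
invertible on $L^2(S^1,\R^{2d})$.
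\end{lem}

\begin{proof}
A unitary trivialization of $\gamma^*TM$, the exponential map, and Moser's
argument with parameter $t$ give a loop of Darboux charts centred at
$\gamma(t)$. In these charts the flow is generated by a Hamiltonian $G_t$ with
$G_t(0)=0$ and $\rd G_t(0)=0$. Let $G^{(2)}_t$ be its quadratic Taylor
polynomial. Subtract from $H_t$ the function
$\varrho(x/r)(G_t-G_t^{(2)})(x)$, where $\varrho$ is a bump function equal to
$1$ near $0$. This change is $O(r)$ in $C^2(M)$, and it preserves $\gamma$ and
its linearized flow. As $r\to0$, contractible orbits of the new Hamiltonians
accumulate only on $\cP(H)$, and the time $2\pi$ maps converge in $C^1$. By
nondegeneracy there are thus no new contractible orbits for small $r$.

The graphs of distinct orbits are disjoint. So we can take $\epsilon$ small,
extend $(\theta_t^\gamma)_*J_0$ to $J_t$, and let $S_\gamma(t)$ be minus the
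Hessian of $G^{(2)}_t$. The kernel of $A_\gamma$ consists of the periodic
solutions of the linearized flow, hence is zero.
\end{proof}

Let $\Pi^\pm$ be the projections onto the positive and negative spectral
subspaces of $A_\gamma$. We apply them to functions $\xi(s,t)$ for each $s$
separately. They commute with $A_\gamma$, so are bounded on each $W^{j,2}(S^1)$.
Hence $\|\Pi^\pm\xi\|_{C^1}\le\mathrm{const}\,\|\xi\|_{C^2}$.

\begin{dfn}
A smooth map $u$ is {\bf $\gamma$-quiet} on a cylinder $I\times S^1$ if it has
the form $u=\theta^\gamma_t(\xi)$ there, with
$|\Pi^\pm\xi|+|\rd\Pi^\pm\xi|<\epsilon$ at every point and for both signs.
\end{dfn}

\begin{lem}\label{lem:quiet}
There is $\delta>0$ with the following property. Let $u:[-1,1]\times S^1\to M$
be smooth, with $u(0,\cdot)$ contractible, and suppose that
$$
\partial_su+J_t(\partial_tu-X_H)=e(s,t,u),\qquad
\tfrac12\textstyle\int|\partial_su|^2+|\partial_tu-X_H|^2\le\delta,
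$$
for an $(s,t)$-dependent vector field $e$ with $\|e\|_{C^3}\le\delta$. Then $u$
is $\gamma$-quiet on $[-\frac12,\frac12]\times S^1$ for some $\gamma\in\cP(H)$.
\end{lem}

\begin{proof}
Consider such maps $u_n$ with $\delta_n\to0$. Their gradients are locally
bounded in the interior, since otherwise rescaling would produce a nonconstant
holomorphic plane of zero energy. By elliptic bootstrapping a subsequence
converges in $C^2_{\rm loc}$. The limit has $\partial_su=0$ and
$\partial_tu=X_H$, so it is an orbit $\gamma\in\cP(H)$. Thus $\xi_n\to0$ in
$C^2$ on $[-\frac12,\frac12]\times S^1$, and $u_n$ is $\gamma$-quiet there for
large $n$.
\end{proof}

\subsection{The decoupled operator}

Fix a smooth $b:\R\to[0,1]$ with $b(s)=0$ for $s\le-1$ and $b(s)=1$ for
$s\ge1$. For $L\ge2$ and $\xi:[-L,L]\times S^1\to\R^{2d}$ define
\begin{align*}
(K_\gamma\xi)(s)&:=b'(s)\bigl(e^{-(s-L)A_\gamma}\Pi^-\xi(L)
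-e^{-(s+L)A_\gamma}\Pi^+\xi(-L)\bigr),\\
D_\gamma&:=\partial_s+A_\gamma-K_\gamma .
\end{align*}
The term $K_\gamma$ is the error in the usual pregluing formula. Subtracting it
makes that formula exact.

\begin{lem}\label{lem:gate}
\begin{enumerate}
\item[(i)] $K_\gamma\xi$ is smooth and supported in $|s|\le1$. There are
constants $c_0,C_j>0$, independent of $L$, with
$\|K_\gamma\xi\|_{C^j}\le C_je^{-c_0L}(\|\xi(-L)\|_{L^2}+\|\xi(L)\|_{L^2})$.
\item[(ii)] $D_\gamma$ commutes with $\Pi^\pm$. If $D_\gamma\xi=0$, then
$\Pi^+\xi=0$ for $s\ge1$ and $\Pi^-\xi=0$ for $s\le-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|s|\le1$ the exponentials multiply an eigenvector of eigenvalue $\sigma$ by
at most $e^{-|\sigma|(L-1)}$, and $|\sigma|$ is bounded away from $0$. This
gives (i). The operator $D_\gamma$ preserves the decomposition into eigenspaces.
If $D_\gamma\xi=0$, the coefficient $f(s)$ of an eigenvector with $\sigma>0$
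solves $f'+\sigma f=-b'e^{-\sigma(s+L)}f(-L)$, so that
$f=(1-b)e^{-\sigma(s+L)}f(-L)$. For $\sigma<0$ one finds
$f=b\,e^{-\sigma(s-L)}f(L)$ in the same way.
\end{proof}

\section{Frames}\label{sec:frames}

Embed $M$ in some $\R^\ell$. In this section all norms are Euclidean. Let
$\D\subset\C$ be the open unit disk and $G$ the group of affine maps
$g(z)=g(0)+g'z$, with coordinates $(g(0),g')\in\C\times\C^*$. A {\bf slice} is a
function of measurable maps $v:\C\to M$ of the form
$$
\textstyle\Phi(v)=\Phi_0+\int_\D\varphi(z)v(z)\ \in\R^4,\qquad
\Phi_0\in\R^4,\quad\varphi\in C_c^\infty(\D,\operatorname{Hom}(\R^\ell,\R^4)).
$$
Put $\Phi_v(g):=\Phi(v\circ g)$. A change of variables moves $g$ from $v$ to
$\varphi$. So $\Phi_v:G\to\R^4$ is smooth, with derivatives bounded locally on
$G$ and uniformly in $v$. We set $\Delta(v):=\det\rd\Phi_v(\id)$.

\begin{dfn}
A {\bf $\Phi$-frame} of $v$ is an element $g\in G$ with $\Phi(v\circ g)=0$ and
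$\Delta(v\circ g)\ge1$. It is {\bf strict} if $\Delta(v\circ g)>1$.
\end{dfn}

These conditions involve only the restriction of $v$ to $g(\D)$. The frames of
$v\circ\tilde g$ are the $\tilde g^{-1}g$, where $g$ runs through the frames of
$v$. Constant maps have no frames.

\begin{lem}\label{lem:frames}
Let $\Phi$ be a slice.
\begin{enumerate}
\item[(i)] Suppose $v_n\to v$ almost everywhere. If frames $g_n$ of $v_n$
converge to $g\in G$, then $g$ is a frame of $v$ and
$\Delta(v_n\circ g_n)\to\Delta(v\circ g)$. Every strict frame of $v$ is such a
limit.
\item[(ii)] There is $\epsilon_\Phi>0$ such that
$\|\rd v\|_{L^2(g(\D))}\ge\epsilon_\Phi$ for every frame $g$ of any
$v\in W^{1,2}_{\rm loc}$.
\item[(iii)] The number of frames of $v$ is bounded in terms of $\Phi$ and an
upper bound for $\|\rd v\|_{L^2(\C)}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), dominated convergence gives $\Phi_{v_n}\to\Phi_v$ in
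$C^\infty_{\rm loc}(G)$. Both claims follow, the second because a frame is a
nondegenerate zero of $\Phi_v$.

Each entry of the matrix $\rd\Phi_v(\id)$ is the $L^2$-product of $\rd v$ with
one of $16$ fixed smooth $\R^\ell$-valued $1$-forms supported in $\D$. By
Hadamard's inequality, a $4\times4$ matrix of determinant at least $1$ has an
entry of modulus at least $\frac12$. The $L^2$-product of $1$-forms is
conformally invariant. So for each frame $g$ there is a form $\eta_g$, equal up
to sign to one of the $16$, with
\begin{equation}\label{eq:coefficient}
\langle\rd v,g_*\eta_g\rangle\ge\tfrac12 .
\end{equation}
This proves (ii).

Part (iii) is an almost orthogonality argument, as for wavelets. The uniform
bounds on $\Phi_{v\circ g}$ and the inverse function theorem give a
neighbourhood $\cO$ of $\id$, independent of $v$, such that each frame $g$ is
the only frame in $g\cO$. So for compact $\cK\subset G$ the number of frames in
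any translate $g\cK$ is at most a constant $N_\cK$. Next, any two of our forms
satisfy $\langle\eta,g_*\tilde\eta\rangle\to0$ as $g$ leaves compact subsets of
$G$. Indeed, if $g'\to0$ then $\|\eta\|_{L^2(g(\D))}\to0$. The case
$g'\to\infty$ is symmetric, and in the remaining case $g(0)\to\infty$ the
supports become disjoint. Given $\epsilon'>0$, choose $\cK$ so that these
products have modulus at most $\epsilon'$ outside $\cK$. Summing
\eqref{eq:coefficient} over $r$ distinct frames gives
$$
\tfrac14r^2\le\|\rd v\|^2\,\bigl\|\textstyle\sum_g g_*\eta_g\bigr\|^2
\le\|\rd v\|^2\bigl(rN_\cK\max\|\eta\|^2+r^2\epsilon'\bigr).
$$
This bounds $r$ once $\epsilon'\|\rd v\|^2\le\frac18$.
\end{proof}

\begin{lem}\label{lem:slices}
Let $\cJ$ be a $C^\infty$-compact set of almost complex structures on $M$. There
are finitely many slices such that every nonconstant $J$-holomorphic map
$v:\CP^1=\C\cup\{\infty\}\to M$ with $J\in\cJ$ has a strict frame for one of
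them.
\end{lem}

\begin{proof}
Since $|\rd v|$ tends to zero at infinity, some $v\circ g$ lies in the set of
maps $\C\to M$ that are $J$-holomorphic for some $J\in\cJ$ and satisfy
$|\rd v|\le|\rd v(0)|=1$. By elliptic estimates this set is compact in
$C^\infty_{\rm loc}$. Having a strict $\Phi$-frame is an open condition by
Lemma~\ref{lem:frames}(i). So it suffices to find one slice for each $v$ in this
set.

Such a map is an immersion near $0$, and a nonzero affine vector field has at
most one zero. Hence the four functions
$\rd v(1),\rd v(i),\rd v(z),\rd v(iz)$ are linearly independent over $\R$ on
every neighbourhood of $0$. Take as rows of $\varphi$ these functions times a
bump function $\varrho\ge0$ with $\varrho(0)>0$. Then $\rd\Phi_v(\id)$ is a
positive definite Gram matrix. Scale $\varphi$ so that $\Delta(v)>1$, and choose
$\Phi_0$ so that $\Phi(v)=0$.
\end{proof}

\section{The moduli spaces}\label{sec:moduli}

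In this section we write down the equation, fix its constants, and define the
sets $\cM_{ij}$ and their weights. A {\bf vector form} on a manifold $B$ is a
smooth $1$-form $Y$ on $B$ with values in vector fields on $M$. For $u:B\to M$
it gives a $u^*TM$-valued form $Y(u)$.

\subsection{The equation}\label{ssec:equation}

Fix a homotopy of compatible structures from the loop $J_t$ to a constant loop,
and let $\cJ$ be the set of all structures that occur in it. Fix slices as in
Lemma~\ref{lem:slices}, and let $\epsilon_0$ be the least of their constants
$\epsilon_\Phi$. The following data depend on numbers $m,L,N$, which will be
chosen in \S\ref{ssec:constants}.

\step{Neck and gates}
Write $z=e^{s+it}$ on $\CP^1\smallsetminus\{0,\infty\}$. The neck is
$[0,R]\times S^1$ with its flat metric, where $R=m(2L+6)$. For $1\le l\le m$ and
$0\le j\le3$ put
$$Z_l^j:=\{|s-s_l|\le L+j\},\qquad s_l:=(2l-1)(L+3).$$
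The blocks $Z_l^3$ tile the neck. We call $Z_l:=Z_l^0$ the $l$-th {\bf gate} and
identify it with $[-L,L]\times S^1$. Choose a smooth family
$(J_z)_{z\in\CP^1}$ in $\cJ$ that equals $J_t$ on the neck. Put
$Y:=h(s)X_H\,\rd t$, where the smooth function $h$ equals $1$ on $[0,R]$,
vanishes outside $[-1,R+1]$, and is monotone on the two remaining intervals.

\step{Gate term}
Multiply $(\theta_t^\gamma)^{-1}$ and $\rd\theta^\gamma_t$ by a cutoff function
that equals $1$ on $B(2\epsilon)$ and vanishes near $\partial B(3\epsilon)$.
Extension by zero gives smooth maps $\Theta_\gamma:S^1\times M\to\R^{2d}$ and
$\Xi_\gamma(t,x):\R^{2d}\to T_xM$. For continuous $u:\CP^1\to M$ define a vector
form that vanishes off the gates and on $Z_l$ is
$$
\textstyle\Gamma_u(s,t,x):=\sum_\gamma\Xi_\gamma(t,x)\,
K_\gamma\bigl[\Theta_\gamma(t,u)|_{Z_l}\bigr](s,t)\;\rd s .
$$
It depends only on the restriction of $u$ to the circles $\partial Z_l$, and
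does so continuously from $L^2$ to $C^\infty$. Since $\Theta_\gamma$ is bounded,
Lemma~\ref{lem:gate}(i) shows that each $C^j$-norm of $\Gamma_u$ is
$O(e^{-c_0L})$, uniformly in $u$.

\step{Frames and colours}
Choose finitely many M\"obius maps $\zeta$ such that the disks $\zeta(\D)$ cover
$\CP^1$. A {\bf type} is a pair $\tau=(\zeta,\Phi)$ of such a map and one of our
slices. Its {\bf region} is $\zeta(2\D)$. A {\bf frame of type $\tau$} of
$u:\CP^1\to M$ is a M\"obius map $\psi=\zeta\circ g$, where $g$ is a
$\Phi$-frame of $u\circ\zeta$ with $|g(0)|,|g'|\le1$. Frames of different types
are regarded as different. The disk $\psi(\D)$ lies in the region, and the
frames of type $\tau$ depend only on the restriction of $u$ to the region.

Fix smooth functions $\kappa:\C^2\to[0,1]$ and $\chi:\R\to[0,1]$ that are
positive exactly on $\D\times\D$ and on $(1,\infty)$, respectively. The
{\bf amplitude} of the frame $\psi=\zeta\circ g$ is
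$$\mu(u,\psi):=\kappa(g(0),g')\,\chi(\Delta(u\circ\psi)).$$
The {\bf colours} of type $\tau$ are the elements of
$\{\tau\}\times\{1,\dots,N\}$. A {\bf colouring} $\bc$ of $u$ is an injective
map that assigns to each frame of $u$ a colour of the same type. If $u$ has
$r_\tau\le N$ frames of each type $\tau$, then its number of colourings is
\begin{equation}\label{eq:colourings}
\textstyle\operatorname{col}(u)=\prod_\tau N!/(N-r_\tau)! .
\end{equation}

\step{Perturbations}
A {\bf perturbation} $\nu$ consists of vector forms on $\CP^1$, namely $\nu_0$
and one form $\nu_c$ for each colour $c$. We require that each $\nu_c$ vanishes
outside $\D$. We also require that over the gates $\nu_0$ takes values in vector
fields that are constant in each chart $\theta_t^\gamma|_{B(2\epsilon)}$.

\medskip
For a parameter $\lambda$, a map $u\in W^{1,4}(\CP^1,M)$, and a colouring $\bc$
of $u$, our equation is
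\begin{equation}\label{eq:main}
\Bigl(\rd u-\lambda\Bigl[Y+\Gamma_u+\nu_0
+\sum_\psi\mu(u,\psi)\,\psi_*\nu_{\bc(\psi)}\Bigr](u)\Bigr)^{0,1}=0 .
\end{equation}
The sum runs over the frames of $u$, and the $(0,1)$-part refers to $J_z$. For
each $u$ the square bracket is a smooth vector form, so solutions are smooth.
Suppose that $\lambda=1$, that $u=\theta_t^\gamma(\xi)$ with $|\xi|<2\epsilon$
on a gate $Z_l$, and that no disk $\psi(\D)$ meets $Z_l$. Then on this gate
\eqref{eq:main} reads
\begin{equation}\label{eq:ongate}
D_\gamma\xi=f_{l,\gamma},
\end{equation}
where $f_{l,\gamma}=\nu_0(\partial_s)+J_0\nu_0(\partial_t)$ is a function of
$(s,t)$ alone.

\subsection{Choice of constants}\label{ssec:constants}

The area of $u$ is $a(u):=\int u^*\omega$. Its energy is
$E_\lambda(u):=\frac12\int|\rd u-\lambda Y(u)|^2$, measured with the metrics
$\omega(\cdot,J_z\cdot)$. For vector forms we use the conformally invariant norm
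$\|Y'\|^2:=\int_{\CP^1}\max_{x\in M,J\in\cJ}|Y'(z,x)|_J^2$. Put
$$\textstyle C:=1+\int_{S^1}(\max H_t-\min H_t)\,\rd t,\qquad E:=kC .$$
The metrics defined by $\cJ$ are uniformly equivalent to the Euclidean one. We
make the following choices, in this order.
\begin{enumerate}
\item[(a)] Take $\delta$ as in Lemma~\ref{lem:quiet}, and so small that energy
at most $\delta$ on a subset of the neck, for $\lambda=1$, implies
$\|\rd u-Y(u)\|_{L^2}<\epsilon_0/2$ on that subset in the Euclidean norm. Take
$m>E/\delta$.
\item[(b)] Take $L$ so large that $\|\Gamma_u\|\le\frac12$ and
$\|\Gamma_u(\partial_s)\|_{C^3}\le\delta/2$ for all $u$.
\item[(c)] Let $C'$ be a Euclidean bound for $|X_H|$ and for the gradients of
all quiet maps. Take the regions so small that any region which meets $Z_l^j$
with $j\le2$ lies in $Z_l^{j+1}$ and has area less than $(\epsilon_0/2C')^2$.
\item[(d)] By Lemma~\ref{lem:frames}(iii), take $N$ so that every $u$ with
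$E_\lambda(u)\le E$ for some $\lambda\in[0,1]$ has at most $N$ frames of each
type.
\item[(e)] Call $\nu$ {\bf small} if $\|\nu_0\|+\sum_c\|\nu_c\|\le\frac12$ and
$\|\nu_0(\partial_s)+J_t\nu_0(\partial_t)\|_{C^3}\le\delta/2$ on the neck. A
small $\nu$ will be fixed after Lemma~\ref{lem:transverse}.
\end{enumerate}

\begin{lem}\label{lem:energy}
For small $\nu$ and $\lambda\in[0,1]$, every solution of \eqref{eq:main}
satisfies $0\le E_\lambda(u)\le a(u)+C$.
\end{lem}

\begin{proof}
Every $u^*TM$-valued $1$-form $\eta$ satisfies
\begin{equation}\label{eq:identity}
\tfrac12|\eta|^2=|\eta^{0,1}|^2+\omega(\eta(\partial_s),\eta(\partial_t)).
\end{equation}
Take $\eta=\rd u-\lambda Y(u)$. By \eqref{eq:main}, (b) and (e), the first term
on the right has integral at most $1$, since each colour is used at most once.
The second equals $\omega(\partial_su,\partial_tu)+\lambda h\,\partial_s(H_t(u))$.
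Its integral is $a(u)-\lambda\int h'H_t(u)\le a(u)+C-1$.
\end{proof}

\subsection{Branches and weights}

Near a given map, the multivalued equation \eqref{eq:main} is a finite list of
ordinary smooth equations.

\begin{lem}\label{lem:branches}
Let $u\in W^{1,4}(\CP^1,M)$ have at most $N$ frames of each type. Then $u$ has a
neighbourhood $\cU$ with the following properties.
\begin{enumerate}
\item[(i)] For $u'\in\cU$ there is a restriction map from the colourings of $u$
onto those of $u'$, all of whose fibres have the same size.
\item[(ii)] For each colouring $\bc$ of $u$, the left hand side of
\eqref{eq:main} for $u'$ and the restricted colouring is a smooth section
$F_\bc(\lambda,u')\in L^4(\Lambda^{0,1}\otimes u'^*TM)$ over $\R\times\cU$.
\end{enumerate}
We call $F_\bc$ a {\bf branch}. Near $u'$ it agrees with the branch of the
restricted colouring.
\end{lem}

\begin{proof}
The functions $\Phi(u'\circ\zeta\circ g)$ and $\Delta(u'\circ\zeta\circ g)$ are
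smooth in $(u',g)$, because $g$ acts only on the test functions. By the implicit
function theorem each frame $\psi$ of $u$ has a locally unique smooth
continuation $\psi(u')$ with $\Phi(u'\circ\psi(u'))=0$. The formula for the
amplitude is smooth in $u'$, and gives zero when $\psi(u')$ is not a frame.

For $u'$ near $u$, all frames of $u'$ are among these continuations. Indeed, let
$u_n\to u$ in $W^{1,4}$, with frames $\zeta\circ g_n$ of a fixed type. Since
$\rd u_n$ is bounded in $L^4$, Lemma~\ref{lem:frames}(ii) keeps $g_n'$ away from
$0$. So a subsequence converges to a frame of $u$, and local uniqueness applies.
The frames of $u'$ are thereby identified with a subset of those of $u$.
Restriction of injective maps to a subset is surjective with fibres of equal
size, and the lemma follows.
\end{proof}

Let $\cB_{ij}$ be the Banach manifold of triples
$(u,p,q)\in W^{1,4}(\CP^1,M)\times P_i\times Q_j$ with $u(0)=\alpha_i(p)$ and
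$u(\infty)=\beta_j(q)$ that satisfy the locally constant conditions
\begin{equation}\label{eq:index}
2c_1(u)+\dim P_i+\dim Q_j-2d=0
\end{equation}
and $a(u)\le E-C$. Solutions in $\cB_{ij}$ with $\lambda\in[0,1]$ have energy at
most $E$. The linearization at a solution, for fixed $\lambda$, is
\begin{align*}
T:\ W^{1,4}(u^*TM)\oplus T_pP_i\oplus T_qQ_j&\to
L^4(\Lambda^{0,1}\otimes u^*TM)\oplus T_{u(0)}M\oplus T_{u(\infty)}M,\\
(\xi,\dot p,\dot q)&\mapsto\bigl(\rd F_\bc\,\xi,\
\xi(0)-\rd\alpha_i\dot p,\ \xi(\infty)-\rd\beta_j\dot q\bigr).
\end{align*}
Here $\rd F_\bc$ is a real Cauchy--Riemann operator plus the variations of
$\Gamma_u$, the frames and the amplitudes. These variations are bounded maps
into smooth forms, hence compact. So $T$ is Fredholm, its kernel consists of
smooth elements, and its index is the left hand side of \eqref{eq:index}. The
space $T_pP_i\oplus T_qQ_j$ has even dimension, and we give it any complex
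structure that induces the product orientation. Then Fact~\ref{fact:sign}
orients $\det T$ and defines $\sgn T=\pm1$ when $T$ is invertible.

\begin{dfn}
$\cM_{ij}$ is the set of $\bu=(u,p,q,\bc)$ such that $(u,p,q)\in\cB_{ij}$ and
$(u,\bc)$ solves \eqref{eq:main} with $\lambda=1$. We put $a(\bu):=a(u)$ and
$$w(\bu):=\sgn T\,/\operatorname{col}(u).$$
\end{dfn}

Invertibility of $T$ will be ensured by Lemma~\ref{lem:transverse}.

\section{Transversality, compactness, and counts}\label{sec:count}

In this section we prove Theorem~\ref{thm:main}(i). We first describe the
possible limits of solutions, and show that generically they have no bubbles.

\subsection{Generic perturbations}

\begin{dfn}\label{def:tree}
A {\bf tree with $r\ge0$ bubbles} consists of $\lambda>0$, points $p\in P_i$ and
$q\in Q_j$, and the following data.
\begin{enumerate}
\item[(i)] Maps $v_0,\dots,v_r:\CP^1\to M$ whose total Chern number satisfies
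\eqref{eq:index}. We call $v_0$ the root and the others bubbles.
\item[(ii)] For each $\rho\ge1$, a point $y_\rho$ in the domain of some
$v_{\rho'}$ with $\rho'<\rho$, such that $v_\rho(\infty)=v_{\rho'}(y_\rho)$.
Following these attachments to the root leads to a point $z_\rho$ in its domain.
All points of the $\rho$-th bubble are said to lie over $z_\rho$, and a point of
the root lies over itself.
\item[(iii)] Points $y_-,y_+$ that lie over $0,\infty$ and are mapped to
$\alpha_i(p),\beta_j(q)$, respectively. The points $y_\rho,y_\pm$ need not be
distinct, but none of them is the point $\infty$ of a bubble.
\item[(iv)] A set of colours, each carried by exactly one component, such that
every bubble carries at least one. A colour $c$ of type $(\zeta,\Phi)$ on the
root comes with a frame $\psi_c$ of $v_0$ of that type, with amplitude
$\mu_c>0$. On a bubble $v_\rho$ it comes with a $\Phi$-frame $\psi_c\in G$ of
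$v_\rho$ such that $z_\rho\in\zeta(\D)$ and
\begin{equation}\label{eq:amplitude}
\mu_c:=\kappa(\zeta^{-1}(z_\rho),0)\,\chi(\Delta(v_\rho\circ\psi_c))>0 .
\end{equation}
\end{enumerate}
The root must solve \eqref{eq:main}, with the sum taken only over the colours it
carries. Each bubble must solve
\begin{equation}\label{eq:bubble}
\textstyle\bigl(\rd v_\rho-\lambda\sum_c\mu_c\,
(\psi_{c*}\nu_c)(v_\rho)\bigr)^{0,1}=0
\end{equation}
with respect to $J_{z_\rho}$, again summing over the colours it carries.
\end{dfn}

The group $G^r$ acts on trees by reparametrizing the bubbles together with their
frames and points. The action is free, even if a bubble is multiply covered,
because $G$ acts freely on each coloured frame.

\begin{lem}\label{lem:transverse}
There is a small perturbation $\nu$ such that for all $i,j$ the following holds.
\begin{enumerate}
\item[(i)] There is no tree with $r\ge1$ bubbles.
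\item[(ii)] All branches over $(0,\infty)\times\cB_{ij}$ are transverse to the
zero section.
\item[(iii)] $T$ is invertible at every element of $\cM_{ij}$.
\end{enumerate}
\end{lem}

\begin{proof}
The perturbations form a separable Fr\'echet space. Choose a sequence in it that
tends to zero and has dense span. This defines a continuous linear map from the
sequence space $\ell^1$ with dense image, and we use $\ell^1$ as parameter
space.

Fix the discrete data of a tree: $i,j,r$, the homology classes, the components
that carry the points and colours, and the coincidences among the points. There
are countably many choices. Consider all configurations with these data that
satisfy (i)--(iv) of Definition~\ref{def:tree}, but not necessarily the
differential equations, with maps of class $W^{2r+3,4}$. The frames are locally
smooth functions of the maps. The $r+2$ incidence conditions are cut out
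transversely: vary the values at $y_\pm$, and then the values at the points
$\infty$ of the bubbles. So the configurations form a separable Banach manifold
of class $C^{2r+2}$, on which the equations define a Fredholm section.

\step{Index}
Two of the $r+2$ points $y_\rho,y_\pm$ are the points $0$ and $\infty$ of the
root. So at most $r$ points are free to move. Counting also $\lambda$, and using
\eqref{eq:index}, the index is at most
$$
\textstyle\sum_{\rho=0}^r\bigl(2d+2c_1(v_\rho)\bigr)+\dim P_i+\dim Q_j
-2d(r+2)+2r+1\;=\;2r+1 .
$$

\step{Universal surjectivity}
Consider a solution; its maps are smooth. We claim that each tuple
$(\eta_0,\dots,\eta_r)$ of smooth $(0,1)$-forms is in the image of the
linearization, if $\nu$ varies in the Fr\'echet space while $\lambda$, $p$, $q$
and all points are fixed.

The form $\eta_0$ is produced by varying $\nu_0$ alone. Indeed, any smooth form
along $v_0$ extends to a vector form of the required kind. By a partition of
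unity on $\CP^1$ this is a local question. Near a point of a gate that is mapped
into $\theta_t^\gamma(B(2\epsilon))$, extend constantly in the chart and cut off
outside a slightly larger ball. Near any other point of a gate, extend with
support away from these balls.

On a bubble, let $D$ be the real Cauchy--Riemann operator obtained by
linearizing \eqref{eq:bubble} with frames and amplitudes held fixed. Pick a
colour $c$ carried by this bubble. By Fact~\ref{fact:linear} we can write
$\eta_\rho=D\xi+\eta'$, where $\eta'$ is smooth and supported in $\psi_c(\D)$,
and $\xi$ is smooth and vanishes at $\infty$ and at all points $y$ on this
bubble. The true linearization in direction $\xi$ differs from $D\xi$ by a sum
of smooth forms, each vanishing outside the disk of one of the bubble's colours.
These forms and $\eta'$ are produced by varying the corresponding $\nu_c$, since
$\lambda\mu_c>0$. No other component carries these colours, so the other
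equations are unaffected. This proves the claim.

With parameters in $\ell^1$ the image is therefore dense. It is also closed,
since it contains the image of a Fredholm operator. So the universal
linearization is onto.

\step{Conclusion}
By Fact~\ref{fact:sard} there is a small $\nu$ for which all these sections are
transverse to zero, as are their restrictions to $\lambda=1$. At any tree the
kernel of the linearization then has dimension at most $2r+1$. It contains the
tangent space of the $G^r$-orbit, which has dimension $4r$. Hence $r=0$, which
is (i).

A solution of \eqref{eq:main} with $\lambda>0$ becomes a tree with $r=0$ when we
forget the frames of amplitude zero. These frames do not contribute to the
linearization, because a nonnegative smooth function has vanishing derivative at
its zeros. With elliptic regularity this gives (ii), and it gives (iii) since
$T$ has index $0$.
\end{proof}

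We fix such a perturbation $\nu$ from now on.

\subsection{Compactness}

\begin{lem}\label{lem:compact}
Let $(\lambda_n,u_n,p_n,q_n)\in[0,1]\times\cB_{ij}$ solve \eqref{eq:main} for
some colourings. Suppose that $\lambda_n=1$ for all $n$, or that $a(u_n)\le0$
for all $n$. Then a subsequence converges in $[0,1]\times\cB_{ij}$, and the
limit solves \eqref{eq:main} for some colouring.
\end{lem}

\begin{proof}
We pass to subsequences without comment. We may assume that the set $I$ of
colours in use is independent of $n$. Let $\psi_{n,c}$ be the frame of $u_n$
with colour $c\in I$, and $\mu_{n,c}$ its amplitude. We may assume that
$\lambda_n,p_n,q_n,\mu_{n,c}$ converge to $\lambda,p,q,\mu_c$, and that
$\Gamma_{u_n}$ converges in $C^\infty$.

\step{The Gromov limit}
Put $B:=\CP^1\times(\CP^1)^I$, with projections $\pr_0$ and $\pr_c$. Define
holomorphic maps $f_n:\CP^1\to B$ and vector forms on $B$ by
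$$
f_n:=\bigl(\id,(\psi_{n,c}^{-1})_{c\in I}\bigr),\qquad
Y_n:=\lambda_n\Bigl(\pr_0^*(Y+\Gamma_{u_n}+\nu_0)
+\textstyle\sum_c\mu_{n,c}\,\pr_c^*\nu_c\Bigr).
$$
Equation \eqref{eq:main} says that $(f_n,u_n):\CP^1\to B\times M$ is holomorphic
for the almost complex structure
$$
(\dot z,\dot x)\mapsto
\bigl(i\dot z,\ J_{\pr_0(z)}(\dot x-Y_n(\dot z))+Y_n(i\dot z)\bigr).
$$
These structures converge in $C^\infty$. They and their limit are tamed by the
sum of $\omega$ and a large multiple of a K\"ahler form on $B$, and the areas of
our spheres are bounded above. So Fact~\ref{fact:gromov} applies, with marked
points $0$ and $\infty$. We obtain a stable map with components
$(f^\rho,v_\rho)$, which are limits of $(f_n,u_n)\circ\phi_n^\rho$ off finite
sets, for M\"obius maps $\phi^\rho_n$.

Each coordinate of $f_n$ has degree one. So in the limit it is a M\"obius map on
exactly one component and constant on all others. The component singled out by
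$\pr_0$ is the root $v_0$, and we may take $\phi_n^0=\id$. We say that the
component singled out by $\pr_c$ carries $c$. Since $u_n\to v_0$ off a finite
set, the restrictions to the circles $\partial Z_l$ converge in $L^2$. Hence
$\Gamma_{u_n}\to\Gamma_{v_0}$.

Parametrize every other component so that its node towards the root is $\infty$.
Then $\phi^\rho_n$ converges, locally uniformly on $\C$, to the constant
$z_\rho=\pr_0\circ f^\rho$. For any $\zeta$ with $\zeta(\infty)\ne z_\rho$ it
follows that $(\phi_n^\rho)^{-1}(\zeta(\infty))\to\infty$. So for a given such
$\zeta$ we can compose $\phi_n^\rho$ with M\"obius maps tending to the identity
to arrange that
\begin{equation}\label{eq:affine}
\zeta^{-1}\circ\phi_n^\rho\in G,\quad\text{with coordinates tending to }
(\zeta^{-1}(z_\rho),0).
\end{equation}

\step{Limits of frames}
If the root carries $c$, then $\psi_{n,c}$ converges to a M\"obius map $\psi_c$.
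By Lemma~\ref{lem:frames}(i) this is a frame of $v_0$ with amplitude $\mu_c$.
Suppose that another component $v_\rho$ carries $c$, of type $(\zeta,\Phi)$.
Then $\psi_{n,c}=\phi_n^\rho\circ g_n$, where $g_n$ converges to the M\"obius
map $\psi_c:=(\pr_c\circ f^\rho)^{-1}$. The disks $\psi_{n,c}(\D)$ lie in
$\zeta(2\D)$, so $z_\rho\ne\zeta(\infty)$ and we can arrange \eqref{eq:affine}.
Then $g_n$ and $\psi_c$ lie in $G$. By Lemma~\ref{lem:frames}(i), $\psi_c$ is a
$\Phi$-frame of $v_\rho$, and $\mu_c\ge0$ is given by the formula in
\eqref{eq:amplitude}. In particular $v_\rho$ is not constant.

Discard the colours with $\mu_c=0$. The holomorphicity of the components then
amounts to the equations in Definition~\ref{def:tree}.

\step{Each nonconstant bubble keeps a colour}
Suppose that $\rho\ne0$, that $v_\rho$ is not constant, and that it carries no
colour with $\mu_c>0$. By \eqref{eq:bubble} it is $J_{z_\rho}$-holomorphic. So by
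Lemma~\ref{lem:slices} it has a strict $\Phi$-frame $g$ for one of our slices.
Choose $\zeta$ with $z_\rho\in\zeta(\D)$ and arrange \eqref{eq:affine}. By
Lemma~\ref{lem:frames}(i) there are $\Phi$-frames $g_n\to g$ of
$u_n\circ\phi_n^\rho$. For large $n$, the maps $\phi_n^\rho\circ g_n$ are frames
of $u_n$ of type $(\zeta,\Phi)$, and their amplitudes have a positive limit.
Every frame of $u_n$ is coloured, so we may assume that these frames all have
the same colour $c$. Then $\psi_{n,c}^{-1}\circ\phi^\rho_n\to g^{-1}$. Thus
$v_\rho$ carries $c$ and $\mu_c>0$, a contradiction.

\step{Absence of bubbles}
Suppose $\lambda>0$. Delete the components $\rho\ne0$ on which $v_\rho$ is
constant. Attach each remaining bubble, and each marked point of a deleted
component, at the node where its path to the root first reaches a remaining
component. The result is a tree as in Definition~\ref{def:tree}. By
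Lemma~\ref{lem:transverse}(i) it has no bubbles, so all $v_\rho$ with $\rho\ne0$
are constant.

The same conclusion holds if $\lambda=0$. In this case \eqref{eq:identity} shows
that each nonconstant $v_\rho$ has positive area, whereas the total area is at
most $0$.

So the components other than the root carry no colours, and are constant in
$B\times M$. By stability, an outermost such component would contain both marked
points. This is impossible, since $\pr_0$ takes different values on them. Hence
the root is the only component, and $u_n\to v_0$ in $C^\infty$. Since
$E_\lambda(v_0)\le E$, Lemma~\ref{lem:branches} applies at $v_0$. A subsequence
consists of zeros of a single branch, so the limit is a zero of that branch.
\end{proof}

\subsection{The counts for nonpositive area}

\begin{lem}\label{lem:count}
The sets $\cM_{ij}$ are finite and satisfy Theorem~\ref{thm:main}(i).
\end{lem}

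\begin{proof}
Finiteness follows from Lemma~\ref{lem:compact}, since locally there are
finitely many branches, and at $\lambda=1$ their zeros are isolated. Now fix
$a\le0$. Let $\cZ\subset[0,1]\times\cB_{ij}$ be the set of points of area $a$
that solve \eqref{eq:main} for some colouring. It is compact by
Lemma~\ref{lem:compact}.

\step{The count at $\lambda=0$}
By \eqref{eq:identity} there is no solution for $a<0$. For $a=0$ the solutions
are the constant maps to points $x=\alpha_i(p)=\beta_j(q)$, and by
\eqref{eq:index} they occur only for complementary dimensions. They have no
frames, and thus exactly one colouring. The linearized equation is
$(\rd\xi)^{0,1}=0$ for $\xi:\CP^1\to T_xM$. By \eqref{eq:identity} and Stokes'
theorem its solutions are the constants. The operator has index $2d$, so it is
onto. Both statements persist along a homotopy of $J_z(x)$ through compatible
structures to a constant one. Hence $T$ is invertible, and has the sign of the
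map
$$
T_xM\oplus T_pP_i\oplus T_qQ_j\to T_xM\oplus T_xM,\qquad
(\xi,\dot p,\dot q)\mapsto(\xi-\rd\alpha_i\dot p,\ \xi-\rd\beta_j\dot q).
$$
This is the local intersection sign, up to a factor that depends only on the
dimensions. So the weighted count $w^0$ at $\lambda=0$ is $0$ for $a<0$ and
$\pm\,\alpha_i\cdot\beta_j$ for $a=0$.

\step{Comparison with $\lambda=1$}
Embed $P_i\times Q_j$ in some $\R^{\ell'}$, and thereby $[0,1]\times\cB_{ij}$ in
the Banach space $\R\times W^{1,4}(\CP^1,\R^\ell)\times\R^{\ell'}$. This space
has smooth bump functions, since the fourth power of the $W^{1,4}$-norm is
smooth. Cover $\cZ$ by finitely many neighbourhoods $\cU_e$ as in
Lemma~\ref{lem:branches}, centred at solutions $u_e$ and consisting of maps of
area $a$. Choose smooth functions $\varrho_e$, supported over $\cU_e$, with sum
$1$ on $\cZ$.

For each colouring $\bc$ of $u_e$, the zero set $\cZ_{e,\bc}\subset\cZ$ of the
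branch $F_\bc$ is a $1$-manifold with boundary at $\lambda=0,1$. It is oriented
by Fact~\ref{fact:sign}, and $\varrho_e$ has compact support on it. Therefore
\begin{equation}\label{eq:stokes}
\sum_{\cZ_{e,\bc}\cap\{\lambda=1\}}\varrho_e\sgn T\ -
\sum_{\cZ_{e,\bc}\cap\{\lambda=0\}}\varrho_e\sgn T
\;=\;\int_{\cZ_{e,\bc}}\rd\varrho_e .
\end{equation}
Average over $\bc$ and sum over $e$. By Lemma~\ref{lem:branches}(i) the left
hand side becomes $w_{ij}(a)-w^0$.

For the right hand side, consider a point of $\cZ$ and a colouring of its map.
If this colouring solves \eqref{eq:main}, take the positive unit tangent vector
to the zero set of its branch, and otherwise take $0$. Let $V$ be the average of
these vectors over all colourings. By Lemma~\ref{lem:branches}, the average over
$\bc$ of the right hand side of \eqref{eq:stokes} is
$\int_\cZ\rd\varrho_e(V)\,\rd\mathcal H^1$. Here $\mathcal H^1$ is the
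one-dimensional Hausdorff measure, which restricts to arc length on each
$\cZ_{e,\bc}$. The field $V$ does not depend on $e$, and
$\sum_e\rd\varrho_e(V)=0$ because $\sum_e\varrho_e$ is constant on $\cZ$. Hence
$w_{ij}(a)=w^0$.
\end{proof}

\section{Cancellation via exchange of tails}\label{sec:exchange}

In this section we prove Theorem~\ref{thm:main}(ii). Throughout, $\lambda=1$.

\subsection{Quiet gates}

We say that $u$ is {\bf $\gamma$-quiet at the gate $Z_l$} if it is
$\gamma$-quiet on $Z_l^1$. By (c) in \S\ref{ssec:constants} and
Lemma~\ref{lem:frames}(ii), such a map has no frames of any type whose region
meets $Z_l$. Every other region lies entirely to the left or to the right of
$Z_l$, that is, on the side of $0$ or of $\infty$. So for such maps, and for
maps near them in $W^{1,4}$, equation \eqref{eq:main} splits into three parts.
On the gate it is \eqref{eq:ongate}. On each side of the gate it involves only
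the restriction of the map and of its colouring to that side.

\begin{lem}\label{lem:common}
For every tuple in $\cT$ there is a gate at which each of its maps $u_i$ is
$\gamma_i$-quiet for some $\gamma_i\in\cP(H)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:energy} the total energy of the $k$ maps is at most
$kC=E<m\delta$. So on some block $Z_l^3$ each of them has energy less than
$\delta$. By (a) and (c) we have $\|\rd u_i\|_{L^2}<\epsilon_0$ on every region
that meets $Z_l^2$. Hence no disk of a frame meets $Z_l^2$. There
\eqref{eq:main} is the equation of Lemma~\ref{lem:quiet}, with
$e=\Gamma_{u_i}(\partial_s)+\nu_0(\partial_s)+J_t\nu_0(\partial_t)$, and
$\|e\|_{C^3}\le\delta$ by (b) and (e). The loops $u_i(s,\cdot)$ are contractible
since they lie on a sphere. Apply Lemma~\ref{lem:quiet} to all cylinders of
length $2$ in $Z^2_l$. The resulting orbit is the same for all of them, because
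the charts are disjoint.
\end{proof}

\subsection{The exchange}

Let $\bu=(u,p,q,\bc)\in\cM_{ij}$ and $\bu'=(u',p',q',\bc')\in\cM_{i'j'}$ be
$\gamma$-quiet at the gate $Z_l$, for the same orbit $\gamma$. Write $\xi,\xi'$
for the two maps in the chart. Define
$$
\tilde u:=\begin{cases}
u&\text{to the left of }Z_l,\\
\theta_t^\gamma(\Pi^+\xi+\Pi^-\xi')&\text{on }Z_l,\\
u'&\text{to the right of }Z_l.
\end{cases}
$$
Let $\tilde\bc$ be given by $\bc$ on the left and $\bc'$ on the right, and put
$\tilde\bu:=(\tilde u,p,q',\tilde\bc)$. Define $\tilde\bu'$ in the same way with
the roles of $\bu$ and $\bu'$ reversed.

\begin{lem}\label{lem:exchange}
Both $\tilde\bu$ and $\tilde\bu'$ are solutions of \eqref{eq:main} that are
$\gamma$-quiet at $Z_l$. Their linearizations are invertible, so they satisfy
\eqref{eq:index} for $(i,j')$ and $(i',j)$, respectively. Exchanging again
returns $\bu$ and $\bu'$. Moreover,
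$$
a(\tilde\bu)+a(\tilde\bu')=a(\bu)+a(\bu'),\qquad
w(\tilde\bu)\,w(\tilde\bu')=w(\bu)\,w(\bu').
$$
\end{lem}

\begin{proof}
By \eqref{eq:ongate} we have $D_\gamma(\xi-\xi')=0$. So Lemma~\ref{lem:gate}(ii)
shows that
$$\tilde\xi:=\Pi^+\xi+\Pi^-\xi'=\xi-\Pi^-(\xi-\xi')=\xi'+\Pi^+(\xi-\xi')$$
solves \eqref{eq:ongate}, equals $\xi$ for $s\le-1$, and equals $\xi'$ for
$s\ge1$. Hence $\tilde u$ is smooth. It is $\gamma$-quiet at $Z_l$, since this
condition bounds the two spectral parts separately. Its frames are therefore
those of $u$ on the left and those of $u'$ on the right. No type occurs on both
sides, so $\tilde\bc$ is a colouring, and all three parts of \eqref{eq:main}
hold. The same applies to $\tilde\bu'$, and the formula shows that a second
exchange undoes the first.

The cycle $\tilde u+\tilde u'-u-u'$ reduces to the image under $\theta^\gamma$
of a $2$-cycle in $S^1\times B(2\epsilon)$. It is thus null-homologous, so the
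sum of the areas is preserved. By \eqref{eq:colourings} we have
$\operatorname{col}(\tilde u)\operatorname{col}(\tilde u')
=\operatorname{col}(u)\operatorname{col}(u')$. It remains to show that
$\widetilde\bT:=\tilde T\oplus\tilde T'$ is invertible and has the same sign as
$\bT:=T\oplus T'$.

\step{A path of invertible operators}
Over the gate we use the chart, and evaluate $(0,1)$-forms on $2\partial_s$.
Then pairs of sections and pairs of forms become functions with values in
$\R^{2d}\otimes\R^2$, and both $\bT$ and $\widetilde\bT$ act on them by
$D_\gamma$. Let $R_\vartheta$ be the rotation of the factor $\R^2$, with
$R_{\pi/2}(x,x')=(x',-x)$. For $0\le\vartheta\le\pi/2$ define $\bT_\vartheta$ by
replacing $D_\gamma$ in $\bT$, on this gate, by
$$R_{\vartheta b(s)}^{-1}\,D_\gamma\,R_{\vartheta b(s)} .$$
This changes $\bT$ by a term of order zero and a smoothing term. So it is a
continuous path of compact perturbations of $\bT_0=\bT$, all of index $0$.

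Consider an element of $\ker\bT_\vartheta$. It is smooth, and we let $\upsilon$
be its restriction to the gate. Then $\eta:=R_{\vartheta b}\upsilon$ lies in
$\ker D_\gamma$. Constant rotations commute with $D_\gamma$ and $\Pi^\pm$, so
$$\hat\upsilon:=\Pi^+\eta+R_\vartheta^{-1}\Pi^-\eta$$
lies in $\ker D_\gamma$ too. By Lemma~\ref{lem:gate}(ii) it agrees with
$\upsilon$ for $|s|\ge1$. Replacing $\upsilon$ by $\hat\upsilon$ therefore gives
an element of $\ker\bT=0$. So our element vanishes off the gate, and
$\hat\upsilon=0$. The latter implies $\Pi^\pm\eta=0$ and hence $\upsilon=0$.
Thus every $\bT_\vartheta$ is invertible, and $\sgn\bT_{\pi/2}=\sgn\bT$.

\step{Comparison of orientations}
Define isomorphisms $U$ from the domain and target of $\bT$ to those of
$\widetilde\bT$ as follows. On the left of the gate, and on the tangent spaces
at $p,p',u(0),u'(0)$, take the identity. On the gate take $R_{\pi b(s)/2}$. On
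the right, and on the tangent spaces at $q,q',u(\infty),u'(\infty)$, take
$(x,x')\mapsto(x',-x)$. The splitting of the equation into three parts gives
$\widetilde\bT\,U=U\,\bT_{\pi/2}$. So $\tilde T$ and $\tilde T'$ are invertible,
and \eqref{eq:index} holds for all four solutions. In particular the dimensions
of $P_i,P_{i'},Q_j,Q_{j'}$ all have the same parity $e$.

The maps $U$ are complex linear except on the summand
$$
T_pP_i\oplus T_qQ_j\oplus T_{p'}P_{i'}\oplus T_{q'}Q_{j'}\;\longrightarrow\;
T_pP_i\oplus T_{q'}Q_{j'}\oplus T_{p'}P_{i'}\oplus T_qQ_j .
$$
Here the interchange of the second and fourth summands changes the orientation
by $(-1)^e$, and so does the factor $-1$ on $T_qQ_j$. Hence this map preserves
the orientation, and Fact~\ref{fact:sign} gives
$\sgn\widetilde\bT=\sgn\bT_{\pi/2}=\sgn\bT$.
\end{proof}

\subsection{Construction of the involution}

\begin{lem}\label{lem:involution}
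The sets $\cM_{ij}$ satisfy Theorem~\ref{thm:main}(ii).
\end{lem}

\begin{proof}
Suppose $\#\cP(H)<k$, and let $(\pi;\bu_1,\dots,\bu_k)\in\cT$. Take the leftmost
gate at which all $k$ maps are quiet; it exists by Lemma~\ref{lem:common}. Two
of the orbits $\gamma_1,\dots,\gamma_k$ at this gate coincide. Take the
lexicographically first pair $i<i'$ with $\gamma_i=\gamma_{i'}$. Exchange the
tails of $\bu_i$ and $\bu_{i'}$, and replace $\pi$ by $\pi\circ(i\,i')$.

By Lemma~\ref{lem:exchange} the new tuple consists of solutions that satisfy
\eqref{eq:index} and have total area $0$. Each area is at least $-C$ by
Lemma~\ref{lem:energy}, hence each is at most $(k-1)C=E-C$. So the new tuple
lies in $\cT$. The product of the weights is unchanged, and $\sgn(\pi)$ is
reversed.

The maps are unchanged to the left of the chosen gate, and at this gate they are
still quiet with the same orbits. So the new tuple selects the same gate and the
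same pair, and repeating the operation returns the original tuple.
\end{proof}

\appendix

\section{Summary of classical results}\label{app}

This appendix states the quoted results in the form in which we use them.

\begin{fact}[{\cite{Th}}]\label{fact:thom}
Every class in $H_i(M;\Q)$ has a nonzero multiple that is represented by a
smooth map from a closed oriented $i$-manifold.
\end{fact}

\begin{fact}[{\cite[\S2.3, Appendices B, C]{MS}}]\label{fact:linear}
A real Cauchy--Riemann operator $D$ with smooth coefficients, on a complex bundle
of rank $d$ over $\CP^1$, is Fredholm from $W^{j+1,4}$ to $W^{j,4}$, of index
$2d+2c_1$. Weak solutions of $D$ and of its formal adjoint with smooth right
hand side are smooth. A solution of either homogeneous equation on a connected
open set is zero if it vanishes on a nonempty open subset. Elliptic regularity
and bootstrapping from $W^{1,4}$ also hold for the nonlinear equation.

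We use the following consequence. \emph{Let $S\subset\CP^1$ be finite and $O$
nonempty and open. Then every smooth $(0,1)$-form equals $D\xi+\eta'$ for smooth
$\xi,\eta'$ with $\xi|_S=0$ and $\eta'$ supported in $O$.} Indeed, $D$ remains
Fredholm on $W^{1,4}$-sections that vanish on $S$. A form in $L^{4/3}$ that
annihilates its image and all such $\eta'$ solves the adjoint equation off $S$
and vanishes on $O$, so it is zero. Thus finitely many $\eta'$ span a complement
of the image, and $\xi$ is smooth by regularity.
\end{fact}

\begin{fact}[{Gromov compactness; \cite[Definition 5.2.1, Theorems 5.2.2, 5.3.1]{MS}}]
\label{fact:gromov}
On a closed symplectic manifold, let tame almost complex structures $J_n$
converge in $C^\infty$ to a tame $J$. Let $U_n$ be $J_n$-holomorphic spheres of
bounded area, nonconstant and with a fixed number of distinct marked points.
Then a subsequence converges to a stable map in the following sense. There are
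$J$-holomorphic spheres $U^\rho$, indexed by the vertices of a tree and agreeing
at the nodes, and M\"obius maps $\phi_n^\rho$, such that:
\begin{itemize}
\item $U_n\circ\phi^\rho_n\to U^\rho$ in $C^\infty_{\rm loc}$ off the nodes.
\item For adjacent $\rho,\rho'$, the maps
$(\phi_n^{\rho'})^{-1}\circ\phi_n^\rho$ converge to the connecting node on
$\rho'$, locally uniformly off the connecting node on $\rho$.
\item Each marked point converges, in the coordinate $\phi_n^\rho$ of some
component, to a marked point of that component.
\item The nodes and marked points on each component are distinct, and a constant
component has at least three of them.
\item $\sum_\rho[U^\rho]=[U_n]$ in homology for large $n$.
\end{itemize}
\end{fact}

\begin{fact}[{Sard--Smale; \cite{Sm}, \cite[Appendix A]{MS}}]\label{fact:sard}
Consider a $C^j$ family, $j\ge1$, of Fredholm sections of index less than $j$
over a separable Banach manifold, with parameters in a separable Banach space.
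If the universal section is transverse to zero, then so are the individual
sections for a residual set of parameters.
\end{fact}

\begin{fact}[{\cite[Appendix A.2, \S3.2]{MS}}]\label{fact:sign}
Let $T$ be a real linear compact perturbation of a complex linear Fredholm
operator. Its determinant line is canonically oriented by the linear homotopy to
that operator, and this orientation is continuous in families. For invertible
$T$ it amounts to a sign $\sgn T$. Equivalently, $\sgn T$ is the Leray--Schauder
sign of $T_\C^{-1}T$, for any invertible complex linear $T_\C$ with $T-T_\C$
compact. The sign is constant along paths of such invertible operators,
multiplicative in direct sums, and invariant under complex linear isomorphisms.
On a finite dimensional summand it depends on the complex structure only through
the orientation.

Suppose that a family of sections of index $0$, with parameter
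$\lambda\in[0,1]$, has linearizations of this kind. Suppose also that it is
transverse to zero, as are the sections at $\lambda=0,1$. Then its zero set is
an oriented $1$-manifold, with boundary orientation $\sgn T$ at $\lambda=1$ and
$-\sgn T$ at $\lambda=0$.
\end{fact}

\end{document}
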